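\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Que}[Thm]{Question}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\begin{quotation}\noindent}
\newcommand{\eq}{\end{quotation}}

\begin{document}

\title{Tempered induced representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a reductive group over a local field, $Q=LU$ a parabolic subgroup and $\pi$ an arbitrary unitary representation of $Q$. We prove that $\Ind_Q^G\pi$ is tempered if and only if $\pi|_L$ is tempered, as conjectured by Benoist and Kobayashi. In characteristic zero we then treat every algebraic subgroup $H$ and every unitary representation $\pi$ of $H$: the representation $\Ind_H^G\pi$ is tempered if and only if the Langlands exponents of the restriction of $\pi$ to a Levi factor of $H$ lie in an explicit zonotope. When it is not tempered, we determine the exact rate of decay of its matrix coefficients.
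\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $G$ be a reductive group over a local field $k$, let $H$ be an algebraic subgroup and let $\pi$ be a unitary representation of $H$. This article decides when the unitarily induced representation $\Ind_H^G\pi$ is tempered, that is, weakly contained in $L^2(G)$. It also measures by how much temperedness fails.

For $k=\R$ and $\pi$ trivial, this is the subject of the series \cite{BK1,BK2,BK3,BK4} of Benoist and Kobayashi, whose basic criterion is
\begin{equation}\label{eqBK}
L^2(G/H)\ \text{is tempered}\quad\Longleftrightarrow\quad \rho_{\g h}\le\rho_{\g g/\g h}.
\end{equation}
Benoist and Liang \cite{BL} made it quantitative and treated all closed subgroups, extending also the work \cite{LWW} on discrete subgroups. A $p$-adic counterpart for unimodular $H$ is discussed in \cite[\S1.7]{BP}.

For general $\pi$, two sufficient conditions are classical. The first is that $\pi$ be tempered. The second is that $L^2(G/H)$ be tempered; this is the Herz majoration principle, applied to tensor products in \cite{BIK}. Neither condition is necessary. The difficulty in going further lies in the unipotent radical of $H$. In \cite{BK2,BK4} it is removed by comparing volumes, which uses the positivity of the coefficients of $L^2(G/H)$. The coefficients of a general $\pi$ oscillate, and we need another method.

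\subsection{Parabolic subgroups}

\bq We begin with the case on which everything else depends. \eq

\begin{Thm}\label{thmpar}
Let $k$ be any local field, $G$ a reductive group over $k$ and $Q=LU$ a parabolic subgroup. For every unitary representation $\pi$ of $Q$,
\[
\Ind_Q^G\pi\ \text{is tempered}\quad\Longleftrightarrow\quad \pi|_L\ \text{is tempered}.
\]
\end{Thm}

For $k=\R$ this is Conjecture 5.11 of \cite{BK4}. It is recorded there that $\Longrightarrow$ holds, and that $\Longleftarrow$ holds when $\pi$ is trivial on $U$ and when $G$ is ${\rm SL}(n,\R)$ or ${\rm SL}(n,\mathbb C)$.

\subsection{Algebraic subgroups}\label{secintalg}

\bq We now state the criterion for an arbitrary pair $(H,\pi)$. \eq

Assume that $k$ has characteristic zero. Let $S\ltimes V$ be a Levi decomposition of the Zariski identity component of $H$, with $S$ reductive and $V$ unipotent. Let $A_S$ be a maximal split torus of $S$ and $\g a_S:=X_*(A_S)\otimes\R$. As in \cite{BK1}, for an algebraic representation $E$ of $A_S$ with weights $\alpha_1,\dots,\alpha_d$, we set
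\[
\rho_E:=\tfrac12\,(|\alpha_1|+\dots+|\alpha_d|)\quad\text{on }\g a_S .
\]
The function which governs the problem is
\begin{equation}\label{eqzeta}
\zeta:=\tfrac12\,(\rho_{\g g/\g h}-\rho_{\g v}).
\end{equation}
We will see in \eqref{eqzeta2} that $\zeta=\sum_i c_i|\alpha_i|$ for some weights $\alpha_i$ and some $c_i\geq0$. It is therefore the support function of the zonotope
\[
Z:=\textstyle\sum_i\,[-c_i\alpha_i,\,c_i\alpha_i]=\{\nu\in\g a_S^*\mid \nu\le\zeta\}.
\]
An irreducible unitary representation $\sigma$ of $S$ has a real Langlands exponent $\nu_\sigma\in\g a_S^*$, which vanishes exactly when $\sigma$ is tempered (Section \ref{seclan}). For any unitary representation $\tau$ of $S$, let $C(\tau)$ be the closed convex hull of the Weyl group orbits of the $\pm\nu_\sigma$, for $\sigma$ in the support of $\tau$.

\begin{Thm}\label{thmzon}
For every unitary representation $\pi$ of $H$,
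\[
\Ind_H^G\pi\ \text{is tempered}\quad\Longleftrightarrow\quad C(\pi|_S)\subset Z .
\]
\end{Thm}

Thus the action of $V$ in $\pi$ plays no role at all. For trivial $\pi$ the condition reads $\frac12\rho_{\g s}\le\zeta$, which is \eqref{eqBK}. For parabolic $H$ one has $Z=\{0\}$.

\subsection{The rate of decay}

\bq Both theorems are cases of one reciprocity law for the decay of matrix coefficients. \eq

Let $A$ be a maximal split torus of $G$, with Weyl group $W$, and let $\kappa\colon G\to\g a:=X_*(A)\otimes\R$ be the Cartan projection. We set $\rho_G:=\frac12\rho_{\g g}$; on the positive chamber this is the usual linear form $\rho$. We fix a $W$-invariant Euclidean norm on $\g a$. For a seminorm $\theta$ on $\g a$ we write $\theta_\eps:=\theta+\eps\|\cdot\|$.

\begin{Def}\label{defthe}
Let $\theta$ be a $W$-invariant seminorm on $\g a$. A unitary representation $\Pi$ of $G$ is \emph{$\theta$-tempered} if, for all smooth vectors $v,v'$ and all $\eps>0$,
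\begin{equation}\label{eqthe}
|\langle\Pi(g)v,v'\rangle|\ll e^{(\theta_\eps-\rho_G)(\kappa(g))}\qquad(g\in G).
\end{equation}
\end{Def}

Being $0$-tempered means being tempered. For $G$ semisimple and $p\ge2$, being $(1-\frac2p)\rho_G$-tempered means being almost $L^p$ (Lemma \ref{lemcho}). We choose $A$ containing $A_S$, so that $\theta$ restricts to $\g a_S$.

\begin{Thm}\label{thmmain}
Let $G$ be a reductive group over $k$ and $H$ an algebraic subgroup. Assume that $k$ has characteristic zero, or that $H$ is parabolic with Levi factor $S$. For every unitary representation $\pi$ of $H$ and every $W$-invariant seminorm $\theta$,
\[
\Ind_H^G\pi\ \text{is $\theta$-tempered}\quad\Longleftrightarrow\quad \pi|_S\ \text{is $(\theta+\zeta)$-tempered}.
\]
\end{Thm}

\begin{Cor}\label{corpol}
The set $C(\Ind_H^G\pi)$ is the smallest $W$-invariant symmetric compact convex set $C\subset\g a^*$ such that
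\[
C(\pi|_S)\subset C|_{\g a_S}+Z .
\]
In particular, $C(\Ind_Q^G\pi)$ is the convex hull of $W\cdot C(\pi|_L)$.
\end{Cor}

In Theorem \ref{thmgen} we also allow $G$ to be non-reductive, which extends \cite[Thm.~1.1]{BK4} to all $\pi$ and all $\theta$. In Corollary \ref{corwhi} we deduce the decay of all Whittaker inductions, including those of Fourier--Jacobi type.

\subsection{Strategy of proof and organization}

Chapter \ref{secdec} gives equivalent forms of $\theta$-temperedness. In Chapter \ref{secdir} we prove the implication $\Longrightarrow$ of Theorem \ref{thmmain} by a local computation.

The heart of the paper is Chapter \ref{secpar}, which proves $\Longleftarrow$ for a parabolic subgroup $Q$. The flag variety $G/Q$ is covered by the $A$-stable charts $wU^-Q/Q$. In a single chart, the action of $A$ in $\Pi=\Ind_Q^G\pi$ involves only $\pi|_L$. The group $U$ intervenes when an orbit passes from one chart to another, and we have no estimate for such a passage. We show that none is needed. We write a large element of $A$ as $b^n$ and insert smoothing operators between the $n$ factors. The smoothed operator $\Pi(b)$ is block triangular with respect to the charts, so at most $|W|$ of the factors are true passages. We bound these trivially. This loses a proportion $O(1/n)$ of the exponent, and $n$ is arbitrary.

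The triangularity is an analytic counterpart of the Bruhat filtration in the geometric lemma of \cite{BZ,Cas}, and is close in spirit to the analysis of gradient flows in \cite{DR}. The insertion of smoothing operators is modelled on the identity $e_Jb^ne_J=(e_Jbe_J)^n$ in $p$-adic Hecke algebras \cite{Cas}.

In Chapter \ref{secalg} we pass to arbitrary $H$, following the reduction to a parabolic subgroup used in \cite{BK2,BK4}.

\section{Decay of matrix coefficients}\label{secdec}

The arguments of this chapter are variants of those of Cowling, Haagerup and Howe \cite{CHH}. For real groups see also \cite{Cow,SW,LWW}. We give proofs, since we need all local fields and all seminorms.

\subsection{Notation}

The field $k$ is $\R$ or non-archimedean; complex groups are viewed as real groups. We identify an algebraic group with its group of $k$-points. Reductive groups are Zariski connected. The notation $f\ll f'$ means that $f\le cf'$ for some constant $c$.

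Let $G$ be reductive, $M$ the centralizer of $A$, and $P=MN$ a minimal parabolic subgroup, with opposite $MN^-$ and modulus $\delta_P$. We define $\log\colon P\to\g a$ by $|\chi(mn)|=e^{\chi(\log mn)}$ for the rational characters $\chi$ of $P$. Let $\g a^+$ be the closed positive chamber, and $M^+$, $A^+$ its preimages in $M$, $A$. Let $K$ be a maximal compact subgroup, special if $k\neq\R$, such that $G=PK=KM^+K$. Then $\kappa(KmK)=\log m$ for $m\in M^+$. For $\mu\in\g a^*$ we set
\[
e_\mu(pk):=\delta_P(p)^{1/2}e^{\mu(\log p)},\qquad \Xi(g):=\int_Ke_0(kg)\,dk=\Xi(g^{-1}).
\]
We use the following standard estimates; see \cite[Prop.~5.1]{Be}, \cite[Ch.~VII]{Kn}, \cite{Wa}, and the convexity theorems of \cite{Ko} and \cite[4.4.4]{BrT}. For some $d\geq 0$,
\begin{align}
&\kappa(xgy)=\kappa(g)+O(1)\quad\text{for $x,y$ in a compact set},\label{eqkap}\\
&{\rm vol}\{g\mid \|\kappa(g)-Y\|\le1\}\ll e^{2\rho_G(Y)}\quad\text{for }Y\in\g a^+,\label{eqvol}\\
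&\textstyle\int_Ke_\mu(kg)\,dk\le e^{\mu(\kappa(g))}\,\Xi(g)\quad\text{for dominant }\mu,\label{eqsph}\\
&\Xi(g)\ll(1+\|\kappa(g)\|)^de^{-\rho_G(\kappa(g))}.\label{eqxi}
\end{align}
Moreover $G=\Omega A^+\Omega$ for some compact set $\Omega$.

For $k=\R$, a set of smooth vectors is \emph{bounded} if it is bounded in the Fr\'echet topology. For $k\ne\R$, it is bounded if it is bounded in norm and fixed by one open subgroup. The translates of a bounded set by a compact set form a bounded set.

\subsection{Equivalent forms of the decay condition}

\bq An integral bound on a total set of vectors implies a uniform bound on operator norms. \eq

\begin{Prop}\label{proequ}
For a unitary representation $\Pi$ of $G$, the following are equivalent.

\noindent $(i)$ $\Pi$ is $\theta$-tempered.

\noindent $(ii)$ There is a total set of vectors $v$ such that, for all $\eps>0$,
\[
\int_G|\langle\Pi(g)v,v\rangle|\,e^{-(\theta_\eps+\rho_G)(\kappa(g))}\,dg<\infty .
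\]

\noindent $(iii)$ For every compact $\Omega\subset G$ and every $\eps>0$ there is $c>0$ such that
\[
\|\Pi(\varphi')\Pi(g)\Pi(\varphi)\|\le c\,e^{(\theta_\eps-\rho_G)(\kappa(g))}
\]
for all $g\in G$ and all Borel functions $\varphi,\varphi'$ bounded by $1$ and supported in $\Omega$.

In this case $c$ may be chosen independent of $\Pi$, and \eqref{eqthe} is uniform for $v,v'$ in bounded sets of smooth vectors.
\end{Prop}

\begin{proof}
$(i)\Rightarrow(ii)$. By \eqref{eqvol}, the integral converges for every smooth vector.

$(ii)\Rightarrow(iii)$. Let $F$ be a Borel function with $|F|\le F_0$, where $F_0$ is bounded, compactly supported and $K$-bi-invariant. We claim that
\begin{equation}\label{eqnor}
\|\Pi(F)\|\le I:=\int_GF_0(g)\,e^{\theta_\eps(\kappa(g))}\,\Xi(g)\,dg .
\end{equation}
Set $T=F^**F$ and $T_0=F_0^**F_0$. The map $R\mapsto\int_GR\,e_\mu$ is multiplicative on the convolution algebra of $K$-bi-invariant functions. The function $\theta_\eps\circ\kappa$ is invariant under $g\mapsto g^{-1}$. Hence \eqref{eqsph} gives $\int T_0^{*n}e_\mu\le I^{2n}$ for every dominant $\mu\le\theta_\eps$.

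Given $m\in M^+$, choose a dominant $\mu\le\theta_\eps$ with $\mu(\log m)=\theta_\eps(\log m)$. Let $\Sigma$ be the support of $T_0$. Since $e_\mu(my)=e_\mu(m)e_\mu(y)$, we have, uniformly in $m$ and $n$,
\[
T_0^{*(n+1)}(m)\ll\int_\Sigma T_0^{*n}(my)\,dy\ll e_\mu(m)^{-1}\int_GT_0^{*n}e_\mu\le I^{2n}e^{-(\theta_\eps+\rho_G)(\log m)} .
\]
Since $|T^{*n}|\le T_0^{*n}$ and $T_0$ is $K$-bi-invariant, we get $\langle\Pi(T)^nv,v\rangle\ll I^{2n}$ for $v$ as in $(ii)$. So the spectral measure of $v$ for the positive operator $\Pi(T)$ is carried by $[0,I^2]$. These vectors are total, and \eqref{eqnor} follows.

Now take $F=\varphi'*\delta_g*\varphi$ and $F_0=1_{K\Omega K}*\delta_g*1_{K\Omega K}$. By \eqref{eqkap} and \eqref{eqxi}, the bound \eqref{eqnor} gives $(iii)$ with $2\eps$ in place of $\eps$ and with $c$ independent of $\Pi$.

$(iii)\Rightarrow(i)$. If $k=\R$, a parametrix for an elliptic element $D\in U(\g g)$ of large order gives $\varphi_1,\varphi_2\in C_c(G)$ such that $v=\Pi(\varphi_1)\Pi(D)v+\Pi(\varphi_2)v$ for all smooth $v$. If $k\neq\R$, then $v=\Pi(e_J)v$, where $e_J$ is the Haar probability of a compact open subgroup $J$ fixing $v$. In both cases $(iii)$ gives \eqref{eqthe}, uniformly on bounded sets.
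\end{proof}

\begin{Lem}\label{lemcho}
$(1)$ $\Pi$ is $\theta$-tempered if and only if every irreducible representation in its support is $\theta$-tempered.

\noindent $(2)$ $\Pi$ is $0$-tempered if and only if it is tempered.

\noindent $(3)$ For $G$ semisimple and $p\geq2$, $\Pi$ is $(1-\frac2p)\rho_G$-tempered if and only if it is almost $L^p$, that is, a dense subspace of vectors has its coefficients in $L^{q}(G)$ for all $q>p$.
\end{Lem}

\begin{proof}
(1) The norm $\|\Pi(F)\|$ is the supremum of $\|\sigma(F)\|$ over the support. Use $(iii)$ with its uniform constant.

(2) The regular representation $\lambda$ satisfies $(ii)$ with $\theta=0$, and $(iii)$ passes to weakly contained representations. Conversely, let $\Pi$ be $0$-tempered, $v$ smooth, $F\in C_c(G)$ and $T=F^**F$. On the support of $T^{*n}$ we have $\|\kappa\|\ll n$ by \eqref{eqkap}. By \eqref{eqvol} and the Cauchy--Schwarz inequality, for every $\eps>0$,
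\[
\langle\Pi(T)^nv,v\rangle\ll e^{\eps n}\|T^{*n}\|_{L^2}\le e^{\eps n}\|\lambda(T)\|^{n-1}\|T\|_{L^2}.
\]
Hence $\|\Pi(F)\|\le\|\lambda(F)\|$, and $\Pi$ is tempered.

(3) Here $\rho_G$ is a norm. By \eqref{eqvol}, condition $(i)$ implies that $\Pi$ is almost $L^p$. By H\"older's inequality, this in turn implies $(ii)$.
\end{proof}

We also need the volume estimate of \cite[Lem.~2.8]{BK2}, in the following form.

\begin{Lem}\label{lemlin}
Let a split torus $A$ act linearly on a $k$-vector space $E$, and unitarily on $L^2(E)$ by $a\varphi(y)=|\det a|^{-1/2}\varphi(a^{-1}y)$. For $\varphi,\varphi'$ dominated by functions in a bounded set of Schwartz functions,
\[
|\langle a\varphi,\varphi'\rangle|\ll e^{-\rho_E(\log a)}\qquad(a\in A).
\]
If $\varphi\geq0$ and $\varphi=1$ near $0$, then $\langle a\varphi,\varphi\rangle\gg e^{-\rho_E(\log a)}$.
\end{Lem}

\begin{proof}
By comparison with products of functions of one weight coordinate, we may assume $E=k$, with weight $\alpha$. Both bounds then come from $|\alpha(a)|^{-1/2}\min(1,|\alpha(a)|)=e^{-|\alpha(\log a)|/2}$.
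\end{proof}

\subsection{Langlands exponents}\label{seclan}

\bq This section is used only to translate Theorem \ref{thmmain} into Theorem \ref{thmzon} and Corollary \ref{corpol}. \eq

\begin{Fact}[Langlands; see {\cite[Ch.~IV, XI]{BW}, \cite{Kn}, \cite{Si}}]
An irreducible unitary representation $\sigma$ of $G$ is the Langlands quotient attached to a parabolic subgroup $M'N'\supset P$, a tempered representation of $M'$ and a dominant $\nu_\sigma\in\g a^*$ invariant under the Weyl group $W'$ of $M'$. Its $K$-finite coefficients are $\ll e^{\nu_\sigma(\kappa(g))}\Xi(g)$. For one of them, say $c$, the function $e^{(\rho_G-\nu_\sigma)(\log a)}|c(a)|$ has a non-zero limit when $a$ runs in the split center of $M'$ and all the roots of $N'$ tend to $+\infty$ on $\log a$.
\end{Fact}

\begin{Lem}\label{lemlan}
$\Pi$ is $\theta$-tempered if and only if $\nu\le\theta$ for all $\nu\in C(\Pi)$.
\end{Lem}

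\begin{proof}
By Lemma \ref{lemcho}(1), we may assume that $\Pi=\sigma$ is irreducible. If $\nu_\sigma\le\theta$, the $K$-finite vectors satisfy $(ii)$. Conversely, if $\sigma$ is $\theta$-tempered, the non-zero limit shows that $\nu_\sigma\le\theta$ on the $W'$-fixed part of $\g a^+$. For $Y\in\g a^+$, the average $Y'$ of $W'Y$ lies in this part. So $\nu_\sigma(Y)=\nu_\sigma(Y')\le\theta(Y')\le\theta(Y)$. Since $\nu_\sigma$ is dominant, $\nu_\sigma\le\theta$ on all of $\g a$.
\end{proof}

The $W$-invariant seminorms are the support functions of the $W$-invariant symmetric compact convex sets. So Theorems \ref{thmpar} and \ref{thmzon} and Corollary \ref{corpol} follow from Theorem \ref{thmmain} and Lemmas \ref{lemcho} and \ref{lemlan}.

\section{The direct implication}\label{secdir}

In this chapter $G$ is any linear algebraic group and $H$ an algebraic subgroup. We realize $\Ind_H^G\pi$ on the square-integrable half-densities on $G/H$ with values in the Hilbert bundle $G\times_H\mathcal H_\pi$.

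\subsection{Slices without returns}

\bq Since $\pi$ oscillates, a lower bound for a coefficient has to come from an exact formula. We construct a chart in which such a formula holds. \eq

Let $A'\subset H$ be a split torus and $E:=\g g/\g h$. An \emph{$A'$-slice} is an analytic map $\tau\colon B\to G$, defined on an open neighborhood $B$ of $0$ in $E$, with the following properties. The map $y\mapsto\tau(y)H$ is a chart of $G/H$, and for $a\in A'$ and $y,y'\in B$,
\begin{equation}\label{eqsli}
a\,\tau(y)H=\tau(y')H\ \Longrightarrow\ ay=y'\ \Longrightarrow\ a\,\tau(y)\,a^{-1}=\tau(y').
\end{equation}

\begin{Lem}\label{lemsli}
An $A'$-slice exists if $k$ has characteristic zero. It exists also if $G$ is reductive, $H=LU$ is parabolic and $A'=A\subset L$.
\end{Lem}

\begin{proof}
In the second case, let $U^-$ be the opposite unipotent radical. Its coordinate ring is positively graded by a cocharacter of $A$. So weight vectors lifting a basis of the cotangent space at $e$ generate this ring freely. This gives an $A$-equivariant isomorphism of varieties $\tau\colon E\to U^-$, which is a slice. It carries Lebesgue measure to a Haar measure.

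In the first case, Chevalley's theorem makes $H$ the stabilizer of a point $x_0$ in the projective space of a $G$-module. An $A'$-stable hyperplane not containing $x_0$ gives an affine chart $E_0$, with origin $x_0$, on which $A'$ acts linearly. View $E$ as an $A'$-stable complement of $\g h$ in $\g g$. The differential of the orbit map embeds $E$ in $E_0$. Let $p\colon E_0\to E$ be an equivariant linear left inverse.

The map $\Phi(X):=p(\exp(X)x_0)$ is a convergent power series with linear term $X$, and each of its homogeneous terms is $A'$-equivariant. The same holds for $\Phi^{-1}$. Hence each homogeneous term of the matrix-valued series $\tau:=\exp\circ\,\Phi^{-1}$ is equivariant. Take for $B$ a small ball on which this series converges. The second implication in \eqref{eqsli} holds term by term. The first one follows by applying $p$, since $p(\tau(y)x_0)=y$.
\end{proof}

\subsection{From the induced representation to the inducing one}

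\begin{Prop}\label{prodir}
Let $L\subset G$ and $S\subset H\cap L$ be reductive subgroups, and assume that an $A_S$-slice exists. Let $\theta$ be an invariant seminorm for $L$ such that
\[
\theta':=\theta+\rho_{\g g/\g h}+\rho_S-\rho_L
\]
is a seminorm on $\g a_S$. If the restriction of $\Pi=\Ind_H^G\pi$ to $L$ is $\theta$-tempered, then $\pi|_S$ is $\theta'$-tempered.
\end{Prop}

\begin{proof}
Fix a test function $\varphi\geq0$ on $B$ equal to $1$ near $0$. For an $H$-smooth vector $v$ of $\pi$, let $f_v$ be the section equal to $\varphi(y)\,[\tau(y),v]\,|dy|^{1/2}$ on the chart and to $0$ elsewhere. When $v$ runs over a bounded set of $H$-smooth vectors, $f_v$ runs over a bounded set of $G$-smooth vectors. By \eqref{eqsli}, for $a\in A_S$,
\[
\langle\Pi(a)f_v,f_{v'}\rangle=\langle\pi(a)v,v'\rangle\,\langle a\varphi,\varphi\rangle_{L^2(E)} .
\]
Lemma \ref{lemlin} and Proposition \ref{proequ} give, uniformly on bounded sets,
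\[
|\langle\pi(a)v,v'\rangle|\ll e^{(\theta_\eps-\rho_L+\rho_{\g g/\g h})(\log a)}=e^{(\theta'_\eps-\rho_S)(\log a)} .
\]
Since $S=\Omega A_S^+\Omega$ with $\Omega$ compact, this bound extends to $S$. So the $H$-smooth vectors, which are dense, satisfy condition $(ii)$ of Proposition \ref{proequ} for $\pi|_S$ and $\theta'$.
\end{proof}

For $G=L$ reductive, one has $\rho_{\g g}=\rho_{\g g/\g h}+\rho_{\g s}+\rho_{\g v}$, and hence $\theta'=\theta+\zeta$. This is a seminorm: $\zeta=0$ for parabolic $H$, and in general we will use \eqref{eqzeta2}. This proves $\Longrightarrow$ in Theorem \ref{thmmain}.

\section{Inducing from a parabolic subgroup}\label{secpar}

In this chapter $k$ is any local field, $G$ is reductive, and $Q=LU\supset P$ is a parabolic subgroup with $A\subset L$. We prove the following.

\begin{Prop}\label{propar}
Let $\theta$ be a $W$-invariant seminorm and $\pi$ a unitary representation of $Q$. If $\pi|_L$ is $\theta$-tempered, then $\Pi:=\Ind_Q^G\pi$ is $\theta$-tempered.
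\end{Prop}

We fix $\eps>0$ and set
\[
\beta(b):=e^{(\theta_\eps-\rho_G)(\log b)}\qquad(b\in A).
\]
We realize $\Pi$ by left translations on the functions $f\colon G\to\mathcal H_\pi$ such that $f(gq)=\delta_Q(q)^{-1/2}\pi(q)^{-1}f(g)$. For any $g\in G$, the square of the norm is
\[
\|f\|^2=\int_K\|f(k)\|^2dk=\int_{U^-}\|f(gu)\|^2du .
\]

\subsection{Dynamics on the flag variety}

\bq An element of $A$ moves the points of $G/Q$ from chart to chart in a monotone way. \eq

Let $\omega$ be the character of $Q$ on the line $\Lambda^{\dim\g u}\g u$. This line is a full weight space of $A$ in $\Lambda^{\dim\g u}\g g$. Let $\Delta(g)$ be the corresponding diagonal matrix entry of $g\in G$. We fix representatives in $G$ of the elements of $W$. For $n\in N^-$ and $p\in P$ one has $\Delta(nwp)=\Delta(w)\omega(p)$, and $\Delta(w)\ne0$ exactly when $w\in L$. By the Bruhat decomposition, $\{\Delta\neq0\}=U^-Q$, and the sets $wU^-Q$ cover $G$.

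We can thus define continuous functions $p_w$ on $X:=G/Q$ by
\[
p_w(gQ):=\frac{|\Delta(w^{-1}g)|}{\max_{w'\in W}|\Delta(w'^{-1}g)|}\in[0,1].
\]
For $t>0$, the set $X_w(t):=\{p_w\geq t\}$ is a compact subset of the chart $wU^-Q/Q$. The sets $X_w(1)$ cover $X$. For $b\in A$ we set
\[
\ell_w(b):=\log|\omega(w^{-1}bw)| .
\]

\begin{Lem}\label{lemdyn}
Let $b\in A$ and $x\in X_w(\frac12)$, and assume that $bx\in X_{w'}(\frac12)$. Then $\ell_{w'}(b)\geq\ell_w(b)-\log4$. If moreover $\ell_{w'}(b)\le\ell_w(b)+R$ with $R\geq0$, then both $x$ and $bx$ belong to $X_w(\frac14e^{-R})$.
\end{Lem}

\begin{proof}
Since $|\Delta(w^{-1}bg)|=e^{\ell_w(b)}|\Delta(w^{-1}g)|$, we have
\[
p_w(bx)\,p_{w'}(x)\,e^{\ell_{w'}(b)}=p_{w'}(bx)\,p_w(x)\,e^{\ell_w(b)}\geq\tfrac14e^{\ell_w(b)} .
\]
Hence $1\geq p_w(bx)\geq\frac14e^{\ell_w(b)-\ell_{w'}(b)}$, which gives both claims.
\end{proof}

We choose a Borel partition $X=\bigsqcup_wB_w$ with $B_w\subset X_w(1)$. We denote by $E_w$ the orthogonal projection onto the sections supported in $B_w$. We fix a symmetric compact neighborhood $O$ of $e$ in $G$ such that $O\cdot X_w(1)\subset X_w(\frac12)$ for all $w$. A \emph{small function} is a Borel function on $G$ bounded by $1$ and supported in $O$.

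\subsection{One step}

\bq The smoothed operator $\Pi(b)$ is block triangular, and the blocks near the diagonal see only $\pi|_L$. \eq

\begin{Lem}\label{lemone}
Let $b\in A$, let $\varphi,\varphi'$ be small functions, and set
\[
T:=E_{w'}\,\Pi(\varphi')\Pi(b)\Pi(\varphi)\,E_w .
\]
$(1)$ If $\ell_{w'}(b)<\ell_w(b)-\log4$, then $T=0$.

\noindent $(2)$ For every $R\geq0$ there is $c_R$, independent of $b,\varphi,\varphi'$, such that $\|T\|\le c_R\,\beta(b)$ whenever $\ell_{w'}(b)\le\ell_w(b)+R$.
\end{Lem}

\begin{proof}
Let $f,f'$ be unit vectors. Set $F:=\Pi(\varphi)E_wf$ and $F':=\Pi(\varphi')^*E_{w'}f'$, so that $\langle Tf,f'\rangle=\langle\Pi(b)F,F'\rangle$. These two sections are supported in $X_w(\frac12)$ and $X_{w'}(\frac12)$ respectively. So (1) follows from Lemma \ref{lemdyn}.

For (2), let $D\subset U^-$ be the compact set with $wDQ/Q=X_w(\frac14e^{-R})$, and let $a:=w^{-1}bw$. We compute in the chart $wU^-Q/Q$:
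\begin{equation}\label{eqcha}
\langle\Pi(b)F,F'\rangle=\delta_Q(a)^{1/2}\int_{U^-}\langle\pi(a)F(wa^{-1}ua),F'(wu)\rangle\,du .
\end{equation}
By Lemma \ref{lemdyn}, the integrand vanishes unless both $u$ and $a^{-1}ua$ lie in $D$.

We now show that the values of $F$ and $F'$ on $wD$ have been smoothed by $L$. The integration formula for $G=KQ$ gives
\[
F(x)=\int_K\pi(\gamma_{x,k})\,(E_wf)(k)\,dk,\qquad\gamma_{x,k}(q):=\varphi(xqk^{-1})\,\delta_Q(q)^{1/2},
\]
where $\pi(\gamma)$ is formed with the left Haar measure of $Q$. A similar formula holds for $F'$. For $x\in wD$, the functions $\gamma_{x,k}$ are uniformly bounded and supported in a fixed compact subset of $Q$. For such a function $\gamma$, writing $q=lz$ with $l\in L$ and $z\in U$, we have
\[
\pi(\gamma)=\int_U\pi(\gamma^z)\,\pi(z)\,dz,\qquad\gamma^z(l):=\gamma(lz).
\]
For two such functions, it follows that
\[
\|\pi(\gamma')^*\pi(a)\pi(\gamma)\|\le\int_{U\times U}\|\pi(\gamma'^{z'})^*\pi(a)\pi(\gamma^z)\|\,dz\,dz'\ll e^{(\theta_\eps-\rho_L)(\log a)},
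\]
by Proposition \ref{proequ}$(iii)$ applied to $\pi|_L$. So the integrand in \eqref{eqcha} is $\ll e^{(\theta_\eps-\rho_L)(\log a)}$.

Finally, in the linear coordinates on $U^-$ given by Lemma \ref{lemsli}, Lemma \ref{lemlin} gives
\[
\delta_Q(a)^{1/2}\,{\rm vol}(D\cap aDa^{-1})\ll e^{-\rho_{\g u}(\log a)} .
\]
Since $\rho_L+\rho_{\g u}=\rho_G$, we get $|\langle Tf,f'\rangle|\ll\beta(a)=\beta(b)$.
\end{proof}

\subsection{Many steps}

\bq In a long product, the number of blocks far from the diagonal is bounded. \eq

\begin{Lem}\label{lemmany}
For every $m\geq|W|$ there is $c$ such that, for all $b\in A$ and all small functions $\varphi_i,\varphi_i'$, the operators $T_i:=\Pi(\varphi_i')\Pi(b)\Pi(\varphi_i)$ satisfy
\[
\|T_m\cdots T_1\|\le c\,\min(1,\beta(b))^{m-|W|}.
\]
\end{Lem}

\begin{proof}
The product is the sum, over all sequences $(w_0,\dots,w_m)$ in $W$, of the products of the blocks $E_{w_i}T_iE_{w_{i-1}}$. Consider a non-zero term and write $\ell_i:=\ell_{w_i}(b)$. By Lemma \ref{lemone}(1), we have $\ell_i\geq\ell_{i-1}-\log4$ for all $i$.

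Set $R:=m\log4$, and call $i$ a \emph{jump} if $\ell_i>\ell_{i-1}+R$. If $i$ is a jump, then $\ell_j>\ell_{i-1}$ for all $j\geq i$, so $w_{i-1}$ never occurs again in the sequence. Hence there are at most $|W|$ jumps.

Every block has norm at most ${\rm vol}(O)^2$. By Lemma \ref{lemone}(2), the blocks which are not jumps also have norm at most $c_R\beta(b)$. The lemma follows.
\end{proof}

\subsection{Inserting the smoothing operators}

\bq A perturbation between two factors of $b^n$ can be pushed to the two ends, where smooth vectors absorb it. \eq

The next lemma holds for any unitary representation $\Pi$ of $G$.

\begin{Lem}\label{lemins}
Let $n\geq2$ and let $\mathcal B$ be a bounded set of smooth vectors. There is $c$ such that, for all $b\in A^+$ and $v,v'\in\mathcal B$, one can write
\[
\langle\Pi(b^n)v,v'\rangle=\sum_j\langle\Pi(b)S_{j,1}\Pi(b)S_{j,2}\cdots S_{j,n-1}\Pi(b)\,v_j,\,v'_j\rangle ,
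\]
where $\sum_j\|v_j\|\,\|v_j'\|\le c$ and each $S_{j,i}$ is a product $\Pi(\varphi)\Pi(\varphi')$ with $\varphi,\varphi'$ small.
\end{Lem}

\begin{proof}
The multiplication $N^-\times P\to G$ is an open embedding. For $g_1,\dots,g_{n-1}$ close to $e$, we define $x_i\in N^-$ and $y_i\in P$ by $x_1=y_1=e$ and
\[
y_ig_i=n_ip_i\in N^-P,\qquad x_{i+1}:=x_i\,(b^in_ib^{-i}),\qquad y_{i+1}:=b^{-1}p_ib .
\]
By induction, $b\,g_1b\cdots g_{i-1}b=x_i\,b^i\,y_i$. Therefore
\begin{equation}\label{eqins}
\langle\Pi(b^n)v,v'\rangle=\langle\Pi(b\,g_1b\cdots g_{n-1}b)\,\Pi(y_n^{-1})v,\ \Pi(x_n)v'\rangle .
\end{equation}
We put $g_i=t_{2i-1}t_{2i}$ and average over $t=(t_1,\dots,t_{2n-2})$.

{\bf First case: $k\neq\R$.} There is a compact open subgroup $J\subset O$ which fixes $\mathcal B$ and has an Iwahori factorization \cite[\S1.4]{Cas}. This means that $J=(J\cap N^-)(J\cap P)$ and that, for all $b\in A^+$,
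\[
b(J\cap N^-)b^{-1}\subset J,\qquad b^{-1}(J\cap P)b\subset J .
\]
For $t\in J^{2n-2}$, the elements $x_n$ and $y_n$ lie in $J$. Averaging \eqref{eqins} gives the lemma with a single term.

{\bf Second case: $k=\R$.} Let $b\in A^+$. In exponential coordinates, conjugation by $b$ on $N^-$ and conjugation by $b^{-1}$ on $N$ are diagonal linear maps with entries in $[-1,1]$. Conjugation by $b$ is trivial on $M$. Hence there is a coordinate cube $O_1\subset O$ around $e$, independent of $b$, such that $x_n$ and $y_n$ are defined for $t\in O_1^{2n-2}$, stay in a compact set, and have all their derivatives in $t$ bounded uniformly in $b$. So the vector-valued functions
\[
u(t):=\Pi(y_n^{-1})v,\qquad u'(t):=\Pi(x_n)v'
\]
have all their derivatives bounded, uniformly in $b\in A^+$ and $v,v'\in\mathcal B$.

Let $O_2$ be a smaller cube. Multiply $u$ and $u'$ by a fixed cut-off function equal to $1$ on $O_2^{2n-2}$, and expand in Fourier series. On $O_2^{2n-2}$ we obtain
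\[
u(t)=\sum_\xi\chi_\xi(t)\,u_\xi,\qquad u'(t)=\sum_\xi\chi_\xi(t)\,u'_\xi ,
\]
with $\sum\|u_\xi\|$ and $\sum\|u'_\xi\|$ uniformly bounded. Each exponential $\chi_\xi$ is a product of functions of modulus $1$ of the single variables $t_i$. Averaging \eqref{eqins} over $O_2^{2n-2}$ gives the lemma, with $j=(\xi,\xi')$.
\end{proof}

\subsection{The converse implication}

\begin{proof}[Proof of Proposition \ref{propar}]
Let $n_0:=|W|+2$, fix $n\geq n_0$, and let $v,v'$ be smooth vectors. Every point of $\g a^+$ is at bounded distance from $n\log A^+$, and $\log$ is proper on $M$. So every $g\in G$ can be written $g=xb^ny$, with $b\in A^+$ and with $x,y$ in a compact set depending only on $n$. Then $\kappa(g)=n\log b+O(1)$.

Apply Lemma \ref{lemins} to the vectors $\Pi(y)v$ and $\Pi(x^{-1})v'$, which lie in a bounded set. In each term, the $n-2$ inner factors $\Pi(b)$ have a small function on each side, so Lemma \ref{lemmany} applies to their product. We bound the two outer factors trivially. Since $\beta(b)^{-1}\le e^{\rho_G(\log b)}$, we get
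\begin{align*}
|\langle\Pi(g)v,v'\rangle|&\ll\min(1,\beta(b))^{n-n_0}\le\beta(b)^n\,e^{n_0\,\rho_G(\log b)}\\
&\ll\exp\Big(\big(\theta_\eps-\rho_G+\tfrac{n_0}{n}\rho_G\big)(\kappa(g))\Big).
\end{align*}
As $\eps$ and $n$ are arbitrary, $\Pi$ is $\theta$-tempered.
\end{proof}

This proves Theorem \ref{thmmain} for parabolic subgroups, and Theorem \ref{thmpar}.

\section{Inducing from an algebraic subgroup}\label{secalg}

In this chapter $k$ has characteristic zero.

\subsection{Three elementary steps}

\bq Once parabolic subgroups are understood, what remains is reductive subgroups and linear fibers. \eq

\begin{Lem}\label{lemred}
Let $S\subset L$ be reductive groups and $\theta$ an invariant seminorm for $L$. If a unitary representation $\pi$ of $S$ is $(\theta+\frac12\rho_{\g l/\g s})$-tempered, then $\Pi=\Ind_S^L\pi$ is $\theta$-tempered.
\end{Lem}

\begin{proof}
The vectors $f(g)=\int_S\varphi(gs)\pi(s)v\,ds$, with $\varphi\in C_c(L)$ and $v$ smooth, are total. They satisfy
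\[
\langle\Pi(g)f,f\rangle=\int_L\int_S\varphi(g^{-1}xs)\,\overline{\varphi(x)}\,\langle\pi(s)v,v\rangle\,ds\,dx .
\]
Where the integrand is non-zero, $g=xsz^{-1}$ with $x,z$ in the support of $\varphi$. By \eqref{eqkap}, the Cartan projection $\kappa_L(g)$ is then at bounded distance from a Weyl conjugate of $\kappa_S(s)$. Therefore
\[
\int_L|\langle\Pi(g)f,f\rangle|\,e^{-(\theta_\eps+\rho_L)(\kappa_L(g))}dg\ll\int_S|\langle\pi(s)v,v\rangle|\,e^{-(\theta_\eps+\rho_L)(\kappa_S(s))}ds .
\]
The last integral is finite, because $\theta+\rho_L=(\theta+\frac12\rho_{\g l/\g s})+\rho_S$. We conclude by Proposition \ref{proequ}.
\end{proof}

\begin{Lem}\label{lemten}
Let $E$ be an algebraic representation of a reductive group $S$. If $\pi$ is $(\theta+\rho_E)$-tempered, then $\pi\otimes L^2(E)$ is $\theta$-tempered.
\end{Lem}

\begin{proof}
By Lemma \ref{lemlin} and the decomposition $S=\Omega A_S^+\Omega$, the coefficients of $\varphi\in C_c(E)$ are $\ll e^{-\rho_E(\kappa_S(s))}$. So the vectors $v\otimes\varphi$, with $v$ smooth, satisfy condition $(ii)$ of Proposition \ref{proequ}.
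\end{proof}

\begin{Lem}\label{lemuni}
Let $G=L\ltimes U$ be a Levi decomposition of a connected algebraic group. Let $H$ be a connected algebraic subgroup with a Levi factor $S\subset L$. Then $S$ is a Levi factor of $F:=HU\cap L$. For every unitary representation $\pi$ of $H$, there is a unitary representation $\pi'$ of $F$ such that
\[
(\Ind_H^G\pi)|_L\simeq\Ind_F^L\pi',\qquad\pi'|_S\simeq\pi|_S\otimes L^2(\g u/(\g u\cap\g h)).
\]
\end{Lem}

\begin{proof}
The group $F$ is the quotient of $H$ by the unipotent group $U\cap H$, whence the first claim. Let $\pi'$ be the restriction to $F$ of $\Ind_H^{HU}\pi$. Since $G/HU=L/F$, the first isomorphism is induction in stages.

For the second one we linearize $HU/H=U/(U\cap H)$, as in \cite[\S4.3]{BK4}. Let $\g u=\g u_1\supset\dots\supset\g u_{r+1}=0$ be the descending central series. Let $\g m_i$ be an $S$-stable complement of $(\g u_i\cap\g h)+\g u_{i+1}$ in $\g u_i$. The map
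\[
(X_1,\dots,X_r)\mapsto\exp X_1\cdots\exp X_r
\]
from $\bigoplus\g m_i\simeq\g u/(\g u\cap\g h)$ to $U$ is $S$-equivariant. By descending induction on $i$, it induces an isomorphism onto $U/(U\cap H)$. It therefore trivializes the bundle on $HU/H$ equivariantly under $S$.
\end{proof}

\subsection{The general criterion}

\begin{proof}[End of proof of Theorem \ref{thmmain}]
Let $H^\circ=S\ltimes V$ be the identity component of $H$. By the theorem of Borel and Tits \cite{BT}, there is a parabolic subgroup $Q=LU$ of $G$ such that $H^\circ\subset Q$ and $V\subset U$. We may choose $L$ containing $S$. As an $S$-module, $\g g/\g q$ is dual to $\g u$. Hence $\rho_{\g g/\g h}=\rho_{\g l/\g s}+\rho_{\g u}+\rho_{\g u/\g v}$, and
\begin{equation}\label{eqzeta2}
\zeta=\tfrac12\rho_{\g l/\g s}+\rho_{\g u/\g v}.
\end{equation}
This is the form announced in Section \ref{secintalg}, and it completes the proof of $\Longrightarrow$ in Chapter \ref{secdir}.

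Conversely, assume that $\pi|_S$ is $(\theta+\zeta)$-tempered. Since $H^\circ$ has finite index in $H$, the representation $\pi$ is contained in $\Ind_{H^\circ}^H(\pi|_{H^\circ})$. So we may assume $H=H^\circ$. Lemma \ref{lemuni}, applied to $H\subset Q$, gives
\[
(\Ind_H^Q\pi)|_L\simeq\Ind_S^L\big(\pi|_S\otimes L^2(\g u/\g v)\big).
\]
By \eqref{eqzeta2} and Lemmas \ref{lemten} and \ref{lemred}, this representation of $L$ is $\theta$-tempered. By Proposition \ref{propar}, the representation $\Ind_H^G\pi=\Ind_Q^G(\Ind_H^Q\pi)$ is $\theta$-tempered.
\end{proof}

The same tools give the statement for a non-reductive ambient group.

\begin{Thm}\label{thmgen}
Let $G$ be any connected linear algebraic group, $H$ an algebraic subgroup, and $S\subset L$ Levi factors of $H^\circ$ and $G$. Then $\zeta:=\rho_{\g g/\g h}+\frac12\rho_{\g s}-\frac12\rho_{\g l}$ is a seminorm on $\g a_S$. For every unitary representation $\pi$ of $H$ and every invariant seminorm $\theta$ for $L$,
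\[
(\Ind_H^G\pi)|_L\ \text{is $\theta$-tempered}\quad\Longleftrightarrow\quad\pi|_S\ \text{is $(\theta+\zeta)$-tempered}.
\]
\end{Thm}

\begin{proof}
Let $F$ be the group attached to $H^\circ$ in Lemma \ref{lemuni}, and let $\zeta'$ be the seminorm \eqref{eqzeta} of the pair $(L,F)$. Then $\zeta=\zeta'+\rho_{\g u/(\g u\cap\g h)}$, so $\zeta$ is a seminorm. The implication $\Longrightarrow$ is Proposition \ref{prodir}. For $\Longleftarrow$ we may again assume $H=H^\circ$. By Lemmas \ref{lemuni} and \ref{lemten}, $\pi'|_S$ is $(\theta+\zeta')$-tempered, and Theorem \ref{thmmain} applies to $\Ind_F^L\pi'$.
\end{proof}

For $\pi$ trivial and $\theta=0$, the condition is $\rho_{\g l}\le2\rho_{\g g/\g h}$, as in \cite[Thm.~1.1]{BK4}.

\subsection{Whittaker induction}

\bq We apply the criterion to a family in which the unipotent radical acts by a Heisenberg representation. \eq

Let $G$ be reductive and let $(e,x,f)$ be an $\g{sl}_2$-triple in $\g g$. Let $\g g=\bigoplus\g g_j$ be the grading defined by $x$, and $\g g^e$ the centralizer of $e$. Let $V:=\exp\g g_{\geq1}$, let $S$ be the identity component of the centralizer of the triple, and let $H:=S\ltimes V$. The element $f$ makes $\g g_1$ a symplectic $S$-module. Together with an additive character of $k$, it defines the Heisenberg--Weil representation $\varpi$ of $\widetilde S\ltimes V$, where $\widetilde S$ is the metaplectic double cover of $S$. For a genuine unitary representation $\sigma$ of $\widetilde S$, the product $\sigma\otimes\varpi$ is a representation of $H$. Definition \ref{defthe} applies to $\sigma$ without change.

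\begin{Cor}\label{corwhi}
The representation $\Ind_H^G(\sigma\otimes\varpi)$ is $\theta$-tempered if and only if $\sigma$ is $(\theta+\frac12\rho_{\g g^e/\g s})$-tempered.
\end{Cor}

\begin{proof}
Here $\zeta=\frac12\rho_{\g g_0/\g s}$, and $\g g^e\simeq\g g_0\oplus\g g_1$ as $S$-modules. So it suffices to show that $\sigma\otimes\varpi$ is $\theta'$-tempered on $S$ if and only if $\sigma$ is $(\theta'+\frac12\rho_{\g g_1})$-tempered.

Write $\g g_1$ as a sum of two $A_S$-stable Lagrangian subspaces, and let $E$ be one of them. Then $\rho_E=\frac12\rho_{\g g_1}$. In the Schr\"odinger model, $A_S$ acts as on $L^2(E)$, up to scalars of modulus one. Compact subsets of $\widetilde S$ preserve bounded sets of Schwartz functions. By Lemma \ref{lemlin}, the coefficients of Schwartz vectors are $\ll e^{-\rho_E(\kappa_S(s))}$. This gives ``if'', by Proposition \ref{proequ}$(ii)$.

For ``only if'', apply the uniform form of \eqref{eqthe} on $A_S$ to the vectors $v\otimes\varphi$, with $\varphi\geq0$ a test function equal to $1$ near $0$. Divide by the lower bound of Lemma \ref{lemlin}, and use $S=\Omega A_S^+\Omega$.
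\end{proof}

\begin{Rem}
Take $G={\rm Sp}_4(k)$ and $e$ a long root vector, so that $H$ is the Jacobi group and $S={\rm SL}_2(k)$. Then $\frac12\rho_{\g g^e/\g s}=\frac12\rho_S$. Let $\sigma$ be the conjugate of the Weil representation $\varpi|_{\widetilde S}$. It is $\frac12\rho_S$-tempered, so $\Ind_H^G(\sigma\otimes\varpi)$ is tempered. Yet $\sigma$ is not tempered, and neither is $L^2(G/H)$, since $\rho_{\g h}=3\rho_{\g g/\g h}$.
\end{Rem}

\subsection{Comments and perspectives}

\bq We end with the limits of the method. \eq

\subsubsection{Closed subgroups}

Let $H$ be any closed subgroup of $G$, with Zariski closure $\overline H$. By induction in stages, Theorem \ref{thmmain} computes the decay of $\Ind_H^G\pi$ from the action of a Levi factor of $\overline H$ in $\Ind_H^{\overline H}\pi$. It gives no information when $H$ is Zariski dense.

\subsubsection{The support}

The restriction $\pi|_S$ determines the convex set $C(\Ind_H^G\pi)$, but not the support of $\Ind_H^G\pi$. For $G={\rm SL}_2(\R)$ and $H=N$, the group $S$ is trivial. A non-trivial character of $N$ induces a representation containing discrete series, while $L^2(G/N)$ contains none.

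\subsubsection{Positive characteristic}

For non-parabolic subgroups we used characteristic zero for slices, for Levi decompositions and for the theorem of Borel and Tits. The criterion itself can be stated without them.

\begin{Que}
Let $k$ have positive characteristic and let $H$ be a smooth subgroup of $G$ with maximal split torus $A'$. Is $\Ind_H^G\pi$ tempered exactly when the smooth coefficients of $\pi$ are $\ll e^{(\rho_{\g g/\g h}-\rho_G)(\log a)+\eps\|\log a\|}$ on $A'$ for all $\eps>0$?
\end{Que}

{\small
\begin{thebibliography}{99}
\bibitem{Be} Y. Benoist, Actions propres sur les espaces homog\`enes r\'eductifs, Ann. of Math. 144 (1996).
\bibitem{BIK} Y. Benoist, Y. Inoue, T. Kobayashi, Temperedness criterion of the tensor product of parabolic induction for $GL_n$, arXiv:2108.12125.
\bibitem{BK1} Y. Benoist, T. Kobayashi, Tempered reductive homogeneous spaces, J. Eur. Math. Soc. 17 (2015).
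\bibitem{BK2} Y. Benoist, T. Kobayashi, Tempered homogeneous spaces II, arXiv:1706.10131.
\bibitem{BK3} Y. Benoist, T. Kobayashi, Tempered homogeneous spaces III, J. Lie Theory 31 (2021).
\bibitem{BK4} Y. Benoist, T. Kobayashi, Tempered homogeneous spaces IV, J. Inst. Math. Jussieu 22 (2023); numbering as in arXiv:2009.10391.
\bibitem{BL} Y. Benoist, S. Liang, On the rate of exponential decay of coefficients on homogeneous spaces, arXiv:2507.02469.
\bibitem{BZ} I. Bernstein, A. Zelevinsky, Induced representations of reductive $p$-adic groups I, Ann. Sci. \'Ec. Norm. Sup. 10 (1977).
\bibitem{BP} R. Beuzart-Plessis, On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad, arXiv:1707.06495.
\bibitem{BT} A. Borel, J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, Invent. Math. 12 (1971).
\bibitem{BW} A. Borel, N. Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., Amer. Math. Soc., 2000.
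\bibitem{BrT} F. Bruhat, J. Tits, Groupes r\'eductifs sur un corps local I, Publ. Math. IH\'ES 41 (1972).
\bibitem{Cas} W. Casselman, Introduction to the theory of admissible representations of $p$-adic reductive groups, notes, 1995.
\bibitem{Cow} M. Cowling, Decay estimates for matrix coefficients of unitary representations of semisimple Lie groups, arXiv:2203.13989.
\bibitem{CHH} M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients, J. Reine Angew. Math. 387 (1988).
\bibitem{DR} N. V. Dang, G. Rivi\`ere, Spectral analysis of Morse--Smale gradient flows, Ann. Sci. \'Ec. Norm. Sup. 52 (2019).
\bibitem{Kn} A. Knapp, Representation theory of semisimple groups, Princeton Univ. Press, 1986.
\bibitem{Ko} B. Kostant, On convexity, the Weyl group and the Iwasawa decomposition, Ann. Sci. \'Ec. Norm. Sup. 6 (1973).
\bibitem{LWW} C. Lutsko, T. Weich, L. Wolf, Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces, arXiv:2402.02530.
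\bibitem{SW} E. Samei, M. Wiersma, Exotic $C^*$-algebras of geometric groups, J. Funct. Anal. 286 (2024).
\bibitem{Si} A. Silberger, The Langlands quotient theorem for $p$-adic groups, Math. Ann. 236 (1978).
\bibitem{Wa} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}
}

\end{document}
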